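\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\gz{\gamma}
\def\dz{\delta}
\def\ez{\epsilon}
\def\lz{\lambda}
\def\d{\,{\rm d}}
\def\bx{{\bf x}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Nonlinear instability and polynomial growth of Sobolev norms for the Dirac-Klein-Gordon system in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\ \ We study the long time behavior of the Dirac-Klein-Gordon system in two space dimensions. For a massless Dirac field and a massive scalar field, the zero solution is known to be asymptotically stable under small, rapidly decaying perturbations. We prove that it is unstable in Sobolev spaces of arbitrarily high order with weight $\langle\bx\rangle^\sigma$, for every $0\le\sigma<1/4$. For $\sigma=0$ and any $\kappa<1/3$, there are arbitrarily small smooth data for which the $H^s$ norm of the spinor eventually exceeds $t^{\kappa s}$, and a generic solution is unbounded in the energy space. In the other direction, we prove for every Dirac mass that the Sobolev norms of all smooth solutions, of any size, grow at most polynomially.

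\section{Introduction}

We consider the Dirac-Klein-Gordon system
\begin{equation}\label{DKG}
\left\{\begin{aligned}
i\gz^\mu\partial_\mu\psi+M\psi&=v\psi,\\
-\Box v+v&=\psi^*\gz^0\psi,
\end{aligned}\right.\qquad (t,\bx)\in[0,\infty)\times\R^2,
\end{equation}
with initial data
\begin{equation}\label{data}
U(0)=(\psi_0,v_0,v_1),\qquad U:=(\psi,v,\partial_tv).
\end{equation}
The spinor $\psi$ takes values in $\mathbb{C}^2$ and has mass $M\ge0$. The scalar field $v$ is real, $\Box=-\partial_t^2+\Delta$, and $\gz^0,\gz^1,\gz^2$ are the $2\times2$ Dirac matrices. We measure solutions by
\[
\|U\|_s^2:=\|\psi\|_{H^s}^2+\|v\|_{H^{s+1/2}}^2+\|\partial_tv\|_{H^{s-1/2}}^2 .
\]
The case $s=0$ is the charge class and $s=1/2$ is the energy space. The charge $\|\psi\|_{L^2}^2$ is conserved. So is the energy, but it has no sign and does not control $\|U\|_{1/2}$.

Building on the null form estimates of D'Ancona, Foschi and Selberg \cite{DFS}, Gr\"unrock and Pecher \cite{GP} proved that \eqref{DKG}-\eqref{data} is globally well-posed for data of any size. Their iteration gives an exponential bound for $\|U(t)\|_0$; see also Selberg \cite{Se}. Asymptotics are known for small and well localized data. For $M=0$, Dong and Wyatt \cite{DW} obtained sharp decay for compactly supported data. Dong, Li, Ma and Yuan \cite{DLMY} and Zhang \cite{Zh} proved decay and linear scattering in weighted Sobolev spaces, with weights of order at least seven in \cite{Zh}. In three space dimensions small data scattering holds with no weight. This was shown by Bejenaru and Herr \cite{BH} for non-resonant masses. Under some angular regularity, it was shown by Candy and Herr \cite{CH} for all positive masses and by Wang \cite{Wa} for vanishing masses.

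In this paper we address two questions left open by these works. Is the two dimensional stability theorem true without weights? How fast can a general solution grow? For $M=0$ the answer to the first question is negative in a strong sense: arbitrarily small smooth data produce solutions whose Sobolev norms tend to infinity at a polynomial rate. For the second, we show that no smooth solution grows faster than a polynomial. To our knowledge these are the first unbounded solutions of \eqref{DKG} and the first polynomial bounds for its large solutions. Norm growth for other Hamiltonian equations has mostly been found on domains with a compact factor; see \cite{CKSTT,Ha,HPTV,GG}. Here it takes place on $\R^2$, in spite of dispersion.

\vspace{0.5em}
\noindent{\bf Main difficulties and key ideas.} Write $\bx=(x,y)$ and let $M=0$. In a suitable representation, the plane wave $\psi=(ae^{i(t-x)/2},0)$, $v=0$ solves \eqref{DKG}. It resonates with a spinor wave moving in the opposite direction and with the scalar wave $\cos t$, and for small $a$ this pair grows at the rate $a/\sqrt2$. This is the classical decay instability of three-wave interaction; see Lu and Texier \cite{LT} for a general theory. There are three obstacles to using it: $a)$ a plane wave has infinite charge; $b)$ the three frequencies are comparable, so no Sobolev norm grows; $c)$ the instability also amplifies every error of approximation.

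For $a)$, we use that the three group velocities are collinear. The plane wave can therefore be replaced by a beam of length $\ell$ and width $w$, where diffraction only requires $w\gg\ell^{1/2}$. In time $\ell$ the beam amplifies a perturbation by $e^{K/\sqrt2}$, where $K=a\ell$. Its charge is $a^2\ell w=K^2w/\ell$, which can be nearly as small as $K^2\ell^{-1/2}$. So a beam with tiny charge can have an enormous gain. This computation explains the weight $1/4$ below. In three dimensions the charge would be $K^2w^2/\ell\gtrsim K^2$.

For $b)$, we observe the interaction in a Lorentz frame with a large Doppler factor $N$. Since the Dirac field is massless, the frequency of the beam drops to about $1/N$, while the frequencies of the amplified waves rise to about $N$. The price is that the initial time slice of the new frame meets the beam up to a time $N^2\ell$ before the interaction. This is far too long for Gronwall's inequality.

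For $c)$, we construct an \emph{exact} beam on this long interval, as a convergent power series in a slowly growing exponential of $t$. On the short interval where the interaction takes place, we use an energy whose growth rate is exactly $a/\sqrt2$. We then pass from an approximate growing mode to a true one, as in Grenier \cite{Gr}. Finally we place infinitely many such configurations in causally disjoint regions. Baire's theorem gives genericity, as in \cite{Ha,GG}.

The upper bound rests on the conservation of charge through hyperboloids, which is used in \cite{DW,Zh} on a fixed forward foliation. We apply it to the backward hyperboloids of an arbitrary point. The Klein-Gordon kernel is constant on these surfaces, and we obtain a logarithmic bound for $\|v\|_{L^\infty}$ in the spirit of Brezis and Gallou\"et \cite{BG}. We combine it with a smoothing estimate coming from the null structure of \cite{DFS}, following the scheme of Bourgain \cite{Bo} and Staffilani \cite{St}.

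\vspace{0.5em}
We now state the results. For $\sigma\ge0$, let $\mathcal X^\sigma$ be the Fr\'echet space of smooth data such that
\[
\|\langle\bx\rangle^\sigma\nabla^k(\psi_0,v_0,v_1)\|_{L^2(\R^2)}<\infty\qquad\mbox{for all }k\in\mathbb N .
\]
In particular $\mathcal X^0=H^\infty$. For a solution of \eqref{DKG} we set
\[
\mathcal M_s(t):=\min\big\{\|\psi(t)\|_{H^s},\ \|v(t)\|_{H^{s+1/2}}\big\}.
\]

\begin{thm}\label{thm1}
Let $M=0$ and $0\le\sigma<1/4$.
\begin{itemize}
\item[$i)$] Let $0<\kappa<(1-4\sigma)/3$ and $\sigma'>\sigma$. For a dense set of data in $\mathcal X^\sigma$, the solution of \eqref{DKG}-\eqref{data} satisfies, for each $s\ge0$,
\begin{equation}\label{lower}
\mathcal M_s(t)\ge t^{\kappa s-\sigma'}\qquad\mbox{for all sufficiently large }t.
\end{equation}
\item[$ii)$] For a dense $G_\delta$ set of data in $\mathcal X^\sigma$, the solution satisfies
\[
\limsup_{t\to\infty}t^{-\beta}\mathcal M_s(t)=\infty\qquad\mbox{for all }s>0\mbox{ and all }\beta<\frac{1-4\sigma}{3}\,s-\sigma .
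\]
\end{itemize}
\end{thm}

By density, the data can be taken arbitrarily small, or arbitrarily close to any given data. For $\sigma=0$, a generic solution is unbounded in every norm $\|\cdot\|_s$ with $s>0$, so it does not scatter in any of them. For $\sigma<1/10$ a generic solution is unbounded in the energy space.

\begin{thm}\label{thm2}
Let $M\ge0$, $s\ge2$ and $\|U(0)\|_s<\infty$. Then the solution of \eqref{DKG}-\eqref{data} satisfies, for all $t\ge0$,
\[
\|v(t)\|_{L^\infty}\le C\log(2+t),\qquad \|U(t)\|_0\le C\langle t\rangle\log^2(2+t),\qquad \|U(t)\|_s\le C\langle t\rangle^{400s},
\]
where $C$ depends only on $s$, $M$ and $\|U(0)\|_s$.
\end{thm}

\begin{rem}\rm
For $M=0$ and data in $H^\infty$, the two theorems show that the maximal growth of $\|\psi(t)\|_{H^s}$ is polynomial, with an exponent between $s/3$ and $400s$. For $0<s<2$, interpolate the upper bound with the charge. We do not determine the sharp exponent, and we do not prove stability for all $\sigma>1/4$. Whether large, rapidly decaying data scatter remains open.
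\end{rem}

Section \ref{s2} collects notation and a bilinear smoothing estimate. In Section \ref{s3} we construct the beam and prove that it is unstable. Theorem \ref{thm1} is proved in Section \ref{s4}, and Theorem \ref{thm2} in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notations}

We write $A\lesssim B$ for $A\le CB$. The constant may depend on fixed exponents and on the number of derivatives taken, but never on the large parameter $\ell$. We use finite speed of propagation and persistence of regularity without comment. Solutions with data in $H^\infty$ are global \cite{GP}, and at each fixed time they depend continuously on the data in $H^\infty$.

After a constant unitary change of the spinor, and possibly a reflection, we may assume that
\[
\gz^0=\begin{pmatrix}0&i\\-i&0\end{pmatrix},\qquad
\alpha^1:=\gz^0\gz^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\alpha^2:=\gz^0\gz^2=\begin{pmatrix}0&-1\\-1&0\end{pmatrix}.
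\]
The Dirac equation becomes $\partial_t\psi+\alpha\cdot\nabla\psi=-i(v-M)\gz^0\psi$. For $M=0$ and $\psi=(p,q)$, the system reads
\begin{equation}\label{pq}
(\partial_t+\partial_x)p=\partial_yq+vq,\qquad
(\partial_t-\partial_x)q=\partial_yp-vp,\qquad
-\Box v+v=2\Im(p\bar q).
\end{equation}
For each $N>0$ it is invariant under the Lorentz boost
\begin{equation}\label{boost}
t'-x'=N(t-x),\quad t'+x'=N^{-1}(t+x),\qquad (p',q',v')=(N^{-1/2}p,\ N^{1/2}q,\ v),
\end{equation}
which leaves $y$ unchanged.

Put $\psi=e^{i(t-x)/2}\Phi$ with $\Phi=(P,Q)$. Then \eqref{pq} is equivalent to
\begin{equation}\label{red}
\mathcal D\Phi=-iv\gz^0\Phi,\qquad -\Box v+v=\Phi^*\gz^0\Phi,
\end{equation}
where
\[
\mathcal D=\partial_t+\mathcal B,\qquad
\mathcal B=\begin{pmatrix}\partial_x&-\partial_y\\-\partial_y&i-\partial_x\end{pmatrix}.
\]
The operator $\mathcal B$ is elliptic and skew-adjoint, and it has constant coefficients.

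\subsection{Rescaled Sobolev spaces}

For $h=(h_1,h_2)$ and a multi-index $J$, let $Z_h^J=(h_1\partial_x)^{J_1}(h_2\partial_y)^{J_2}$ and
\[
\|f\|_{H^k_h}^2:=\frac1{h_1h_2}\sum_{|J|\le k}\|Z^J_hf\|_{L^2(\R^2)}^2 .
\]
This is the usual $H^k$ norm of $f(h_1x,h_2y)$. Hence, for $k\ge2$ and $|J|\le k-2$, we have uniformly in $h$
\begin{equation}\label{sob}
\|fg\|_{H^k_h}\lesssim\|f\|_{H^k_h}\|g\|_{H^k_h},\qquad
\|Z_h^Jf\|_{L^\infty}+h_2^{-1/2}\|Z_h^Jf\|_{L^\infty_xL^2_y}\lesssim\|f\|_{H^k_h}.
\end{equation}

\subsection{A bilinear smoothing estimate}

This subsection is needed only for Theorem \ref{thm2}. Fix $b=15/32$ and $\theta=1/20$. Let $D=-i\nabla$ and $\Pi_\pm(\xi)=\frac12(I\pm\alpha\cdot\xi/|\xi|)$. With $\tilde u(\omega,\xi)$ the space-time Fourier transform, define
\[
\|u\|_{X_\pm^{s,c}}=\|\langle\xi\rangle^s\langle\omega\pm|\xi|\rangle^c\tilde u\|_{L^2},\qquad
\|\psi\|_{X_D^{s,c}}=\sum_\pm\|\Pi_\pm(D)\psi\|_{X^{s,c}_\pm}.
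\]
We recall the standard linear estimate \cite{GTV}. Suppose that $(\partial_t\pm i|D|)u=F$ or $(\partial_t\pm i\langle D\rangle)u=F$ on an interval $I=[t_0,t_1]$ with $|I|\le1$. Since $b<1/2$, sharp time cut-offs are allowed, and
\begin{equation}\label{lin}
\|1_Iu\|_{X_\pm^{s,b}}\lesssim\|u(t_0)\|_{H^s}+|I|^{1/16}\|1_IF\|_{X_\pm^{s,-b}} .
\end{equation}

\begin{lem}\label{bil}
Let $s\ge0$ and $v=\Re z$. Then
\begin{align}
\|v\gz^0\psi\|_{X_D^{s,-b}}&\lesssim\|z\|_{X_+^{1/2,b}}\|\psi\|_{X_D^{s-\theta,b}}+\|z\|_{X_+^{s+1/2-\theta,b}}\|\psi\|_{X_D^{0,b}},\label{bil1}\\
\|\psi^*\gz^0\psi\|_{X_+^{s-1/2,-b}}&\lesssim\|\psi\|_{X_D^{0,b}}\|\psi\|_{X_D^{s-\theta,b}}.\label{bil2}
\end{align}
\end{lem}

\begin{proof}
For $j=0,1,2$, let $u_j$ have Fourier support in $\{\langle\xi\rangle\sim\lz_j,\ \langle\omega\pm_j|\xi|\rangle\sim L_j\}$. Let $u_0$ be a scalar, and let $u_j=\Pi_{\pm_j}u_j$ be spinors for $j=1,2$. We claim that
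\begin{equation}\label{tri}
\Big|\int u_0\,u_2^*\gz^0u_1\d\bx\d t\Big|\lesssim\lz_0^{1/2}\lz_{\max}^{-1/16}\prod_{j=0}^2L_j^{7/16}\|u_j\|_{L^2}.
\end{equation}
We may assume that the two largest $\lz_j$ are comparable. With $\lz_-=\min\{\lz_1,\lz_2\}$, this gives $\lz_{\min}\lz_{\max}\lesssim\lz_0\lz_-$. Let $L=\max L_j$, and let $L',L''$ be the other two modulations.

Let $\vartheta$ be the angle between $\pm_1\xi_1$ and $\pm_2\xi_2$. Since $\gz^0\Pi_\pm=\Pi_\mp\gz^0$, the symbol $\Pi_{\pm_2}(\xi_2)\gz^0\Pi_{\pm_1}(\xi_1)$ is $O(\vartheta)$. Put $m=\pm_1|\xi_1|-(\pm_2|\xi_2|)$. On the support of the integrand we have $\big||m|-|\xi_1-\xi_2|\big|\lesssim L$. Therefore
\[
2|\xi_1||\xi_2|(1-\cos\vartheta)=\big|m^2-|\xi_1-\xi_2|^2\big|\lesssim L(|\xi_1|+|\xi_2|),
\]
and so $\vartheta\lesssim\min\{1,(L/\lz_-)^{1/2}\}\le(L/\lz_-)^{7/16}$.

After extracting this factor, we replace each $\tilde u_j$ by its modulus. Bernstein's inequality in time and the frequency localized Strichartz estimate give
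\[
\|u_j\|_{L^4_tL^2_\bx}\lesssim L_j^{1/4}\|u_j\|_{L^2},\qquad
\|u_j\|_{L^4_tL^\infty_\bx}\lesssim\lz_j^{3/4}L_j^{1/2}\|u_j\|_{L^2}.
\]
Put the factor with modulation $L$ in $L^2_t$ and the other two in $L^4_t$. One factor must be put in $L^\infty_\bx$. We can take the factor of lowest frequency and use Bernstein's inequality in space, or take one of the $L^4_t$ factors and use the Strichartz estimate. The resulting constant is at most
\[
\min\big\{\lz_{\min}(L'L'')^{1/4},\ \lz_{\max}^{3/4}(L'L'')^{1/2}\big\}\le\lz_{\min}^{1/2}\lz_{\max}^{3/8}(L'L'')^{3/8}.
\]
Since $\lz_-^{-7/16}\lz_{\min}^{1/2}\lz_{\max}^{3/8}\le\lz_-^{-1/2}\lz_{\min}^{1/2}\lz_{\max}^{7/16}\lesssim\lz_0^{1/2}\lz_{\max}^{-1/16}$, the claim follows.

Now \eqref{bil1} and \eqref{bil2} follow by duality. The output frequency is at most a constant times the larger input frequency, and we assign $s-\theta$ derivatives to that input. The remaining factor $\lz_{\max}^{-1/80}$ makes the frequency sums converge. The modulation sums converge because $b>7/16$.
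\end{proof}

\section{An unstable beam}\label{s3}

In this section and the next, $M=0$.

\subsection{Choice of parameters}

Fix $0<\nu<1/2$ and $0<\ez\le\min\{\nu,1-2\nu\}/30$. For large $\ell$ we set
\begin{equation}\label{par}
N=\ell^\nu,\qquad K=\ell^\ez,\qquad a=K/\ell,\qquad R=4N^2\ell,\qquad w=K^{10}N\ell^{1/2}.
\end{equation}
These choices imply
\begin{equation}\label{small}
N^{-1}+Rw^{-2}+Ra^2\lesssim K^{-20},\qquad a\le N^{-1},\qquad N\le w\le\ell .
\end{equation}
Let $\phi\in C_c^\infty((-1,1))$ satisfy $0\le\phi\le1$, with $\phi=1$ on $[-1/2,1/2]$. The solutions constructed below do not depend on the Sobolev index $k$. Estimates involving $k$ hold for $\ell\ge\ell_0(k)$.

\subsection{Construction of an exact beam}

Define $\Phi^0=(P^0,Q^0)$ by
\[
P^0=a\,e^{(t-x)/R}\,\phi\Big(\frac{x}{2R}\Big)\phi\Big(\frac yw\Big),\qquad Q^0=-i\partial_yP^0 .
\]

\begin{prop}\label{beam}
For large $\ell$ there are smooth functions $\Phi_*=(P_*,Q_*)$ and $v_*$ on $\{t\le R\}$ which solve \eqref{red} in $\{|x|\le R\}$. For every $k\ge2$, $j\le k$ and $t\le R$, they satisfy the following estimates in the norm of $H^k_{(R,w)}$:
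\begin{equation}\label{beamest}
\begin{gathered}
\|(R\partial_t)^j(\Phi_*-\Phi^0)\|\lesssim aK^{-20},\qquad \|(R\partial_t)^jP_*\|\lesssim a,\\
\|(R\partial_t)^jQ_*\|\lesssim a/N,\qquad \|(R\partial_t)^jv_*\|\lesssim a^2 .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal A^k$ be the space of series
\[
F=\sum_{n\ge1}e^{nt/R}F_n(x,y),\qquad \|F\|_{\mathcal A^k}:=\sum_{n\ge1}e^{2n}\|F_n\|_{H^k_{(R,w)}}<\infty .
\]
By \eqref{sob} it is an algebra with a uniform constant. It is closed under complex conjugation. For $t\le R$ we have $\|(R\partial_t)^jF(t)\|_{H^k_{(R,w)}}\lesssim_j\|F\|_{\mathcal A^k}$.

On the $n$-th coefficient, $\mathcal D$ acts as $n/R+\mathcal B$, and $-\Box+1$ acts as $n^2/R^2+1-\Delta$. As $\mathcal B$ is skew-adjoint, both operators have inverses on $\mathcal A^k$, and
\[
\|\mathcal D^{-1}\|\le R,\qquad \|(-\Box+1)^{-1}\|\le1 .
\]
A direct computation gives $\mathcal D\Phi^0=(F^0,0)+E^0$, where
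\[
F^0=(\partial_t+\partial_x)P^0,\qquad E^0=\big(-\partial_yQ^0,\ (\partial_t-\partial_x)Q^0\big).
\]
The function $F^0$ vanishes for $|x|\le R$. Moreover,
\[
\|\Phi^0\|_{\mathcal A^k}\lesssim a,\qquad \|E^0\|_{\mathcal A^k}\lesssim aw^{-2}+a(wR)^{-1}.
\]
Consider the equation
\[
\Phi=\Phi^0-\mathcal D^{-1}\big(E^0+i\,V(\Phi)\gz^0\Phi\big),\qquad V(\Phi):=(-\Box+1)^{-1}(\Phi^*\gz^0\Phi).
\]
On the ball $\|\Phi-\Phi^0\|_{\mathcal A^k}\le a$, the right hand side has Lipschitz constant $O(Ra^2)$. Its distance from $\Phi^0$ is $O(a(Rw^{-2}+w^{-1}+Ra^2))$. By \eqref{small} there is a unique fixed point $\Phi_*$ in the ball, and $\|\Phi_*-\Phi^0\|_{\mathcal A^k}\lesssim aK^{-20}$. By uniqueness it does not depend on $k$.

The function $v_*:=V(\Phi_*)$ is real and has norm $O(a^2)$. We have $\mathcal D\Phi_*=-iv_*\gz^0\Phi_*+(F^0,0)$, so \eqref{red} holds for $|x|\le R$. For each fixed $\ell$, ellipticity shows that $\mathcal D^{-1}$ maps $\mathcal A^k$ into $\mathcal A^{k+1}$. Hence the solution is smooth.

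It remains to bound $Q_*$. The second component of the Dirac equation reads
\[
iQ_*=\partial_yP_*-v_*P_*-(\partial_t-\partial_x)Q_* .
\]
Using the estimates already proved with one more derivative, we see that the right hand side is $O(a/w+a^3+a/R)=O(a/N)$.
\end{proof}

\subsection{Growth of a perturbation}

Where $(\Phi_*,v_*)$ solves \eqref{red}, so does $(\Phi_*+\Theta,v_*+\eta)$, provided that $W=(\Theta,\eta)$ satisfies
\begin{equation}\label{pert}
\left\{\begin{aligned}
\mathcal D\Theta+i\gz^0(v_*\Theta+\eta\Phi_*)&=-i\eta\gz^0\Theta,\\
-\Box\eta+\eta-2\Re(\Theta^*\gz^0\Phi_*)&=\Theta^*\gz^0\Theta .
\end{aligned}\right.
\end{equation}
We denote the left hand side by $\mathcal LW$, write $\Theta=(\Theta_1,\Theta_2)$, and set
\[
\mu=\frac a{\sqrt2},\qquad T=\ell+\frac1a,\qquad \dz(t)=aK^{-10}e^{\mu(t-\ell)} .
\]
Note that $\dz(t)\le3aK^{-10}$ for $t\le T$.

\begin{prop}\label{inst}
For large $\ell$ there is a smooth solution $W$ of \eqref{pert} on $[0,T]\times\R^2$, with Cauchy data supported in $\{\ell/40\le x\le2\ell,\ |y|\le w\}$, which has the following properties.
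\begin{itemize}
\item[$i)$] For $0\le t\le7\ell/10$, each space-time derivative of $W$ is $O(e^{-K/5})$ in $L^\infty$.
\item[$ii)$] In the region $\mathcal Q=\{|t-\ell|\le1/a,\ \ell/20\le x\le\ell/5,\ |y|\le w/8\}$ we have
\begin{equation}\label{asym}
|\Theta_2-\dz(t)e^{-it}|+|\eta+\sqrt2\,\dz(t)\cos t|\lesssim K^{-7}\dz(t).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
Let $h=(\ell/K,w/K)$, fix $k\ge2$, and define
\[
\|W\|^2:=\|\Theta\|_{H^k_h}^2+\tfrac12\big(\|\eta\|_{H^k_h}^2+\|\partial_t\eta\|_{H^k_h}^2+\|\nabla\eta\|_{H^k_h}^2\big).
\]
All perturbations below are supported in $\Omega=\{0\le t\le T,\ |x|\le4\ell\}$. On $\Omega$ we have $e^{(t-x)/R}=1+O(N^{-2})$. So \eqref{beamest} and \eqref{sob} give, on $\Omega$,
\begin{equation}\label{coef}
|\Phi_*|\le a(1+CK^{-20}),\qquad |Z_h^J\Phi_*|\lesssim a/K\ \ (|J|\ge1),\qquad |Z^J_hv_*|\lesssim a^2 .
\end{equation}
They also give
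\begin{equation}\label{flat}
|Z_h^J(\Phi_*-(a,0))|\lesssim aK^{-20}\qquad\mbox{on }\Omega\cap\{|y|\le w/2\}.
\end{equation}

{\bf Step 1.} We prove that, for $W$ supported in $\Omega$,
\begin{equation}\label{energy}
\frac{\rm d}{{\rm d}t}\|W\|\le\Big(\mu+\frac C\ell\Big)\|W\|+C\|\mathcal LW\|_{H^k_h}.
\end{equation}
Suppose first that $\mathcal LW=0$, and put $\zeta=\Theta^*\gz^0\Phi_*$. Then
\[
\frac{\rm d}{{\rm d}t}\int\Big(|\Theta|^2+\tfrac12\big(\eta^2+\eta_t^2+|\nabla\eta|^2\big)\Big)\d\bx=2\int\big(\eta\Im\zeta+\eta_t\Re\zeta\big)\d\bx .
\]
By the Cauchy-Schwarz inequality,
\[
2(\eta\Im\zeta+\eta_t\Re\zeta)\le2|\Phi_*||\Theta|(\eta^2+\eta_t^2)^{1/2}\le\sqrt2\,|\Phi_*|\Big(|\Theta|^2+\tfrac12(\eta^2+\eta_t^2)\Big).
\]
By \eqref{coef}, $\sqrt2|\Phi_*|\le2\mu+C/\ell$. Now apply the same computation to $Z_h^JW$ for $|J|\le k$, keeping the source term. By \eqref{coef}, the commutators are bounded by $C(a/K+a^2)\|W\|\le C\ell^{-1}\|W\|$. This proves \eqref{energy}.

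{\bf Step 2.} We construct an approximate growing mode. Choose a real $\phi_1\in C_c^\infty((1/40,2))$ with $\phi_1=1$ on $[1/20,3/2]$. Let $f,g$ be the real solution of
\begin{equation}\label{env}
(\partial_t-\partial_x)f=\mu g,\qquad\partial_tg=\mu f,\qquad f|_{t=0}=g|_{t=0}=\dz(0)\,\phi_1\Big(\frac x\ell\Big)\phi\Big(\frac{4y}w\Big).
\end{equation}
It is supported in $\{-t\le x\le2\ell,\ |y|\le w/4\}$. Its value at $(t,x,y)$ depends only on the data on $[x,x+t]\times\{y\}$. Hence
\begin{equation}\label{exact}
f=g=\dz(t)\qquad\mbox{in }\mathcal Q .
\end{equation}
The $L^2$ norm of $(f,g)$ grows at most like $e^{\mu t}$, and \eqref{env} commutes with spatial derivatives. Thus $\|(f,g)\|_{H^k_h}\lesssim K\dz(t)$ for every $k$. The factor $K$ comes from the normalization of $H^k_h$. In this estimate, each additional $\partial_t$ or $\partial_x$ gains a factor $a$, and each additional $\partial_y$ gains a factor $1/w$.

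Define $W^{\rm ap}=(\Theta^{\rm ap},\eta^{\rm ap})$ by
\[
\Theta^{\rm ap}_1=i\partial_yf\,e^{-it},\qquad
\Theta_2^{\rm ap}=fe^{-it}-\tfrac i2\mu g\,e^{it},\qquad
\eta^{\rm ap}=-\sqrt2\,g\cos t .
\]
Then $\|W^{\rm ap}\|\lesssim K\dz(t)$. Let $\mathcal L_0$ be the operator $\mathcal L$ with $(\Phi_*,v_*)$ replaced by $((a,0),0)$. The three components of $\mathcal L_0W$ are
\[
(\partial_t+\partial_x)\Theta_1-\partial_y\Theta_2,\qquad
(\partial_t-\partial_x+i)\Theta_2-\partial_y\Theta_1+a\eta,\qquad
-\Box\eta+\eta+2a\Im\Theta_2 .
\]
We have $a\eta^{\rm ap}=-\mu g(e^{it}+e^{-it})$. Using \eqref{env}, we find that the components of $\mathcal L_0W^{\rm ap}$ are
\begin{gather*}
i(\partial_t+\partial_x)\partial_yf\,e^{-it}+\tfrac i2\mu\,\partial_yg\,e^{it},\\
-\tfrac i2\mu(\partial_t-\partial_x)g\,e^{it}-i\partial_y^2f\,e^{-it},\\
(\sqrt2\,\Box g-a\mu g)\cos t .
\end{gather*}
Their $H^k_h$ norms are $O\big((a^2+a/w+w^{-2})K\dz(t)\big)$, and $a^2+a/w+w^{-2}\lesssim aK^{-20}$ by \eqref{small}. We bound $(\mathcal L-\mathcal L_0)W^{\rm ap}$ by \eqref{coef} and \eqref{flat}, and obtain
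\begin{equation}\label{res}
\|\mathcal LW^{\rm ap}\|_{H^k_h}\lesssim aK^{-19}\dz(t).
\end{equation}

{\bf Step 3.} Let $W$ solve \eqref{pert} with the Cauchy data of $W^{\rm ap}$ at $t=0$, and put $E=W-W^{\rm ap}$. We make the bootstrap assumption $\|E(t)\|\le K\dz(t)$. By \eqref{sob}, the right hand side of \eqref{pert} then has norm $O(K^2\dz(t)^2)=O(aK^{-8}\dz(t))$. From \eqref{energy} and \eqref{res} we get
\[
\frac{\rm d}{{\rm d}t}\frac{\|E\|}{\dz}\le\frac C\ell\,\frac{\|E\|}{\dz}+CaK^{-8}.
\]
Since $E(0)=0$ and $aT\le2K$, it follows that
\begin{equation}\label{err}
\|E(t)\|\lesssim K^{-7}\dz(t).
\end{equation}
This improves the bootstrap assumption. So $W$ exists on $[0,T]$ and \eqref{err} holds there.

Property $ii)$ follows from \eqref{exact}, \eqref{err} and \eqref{sob}. For $t\le7\ell/10$ we have
\[
\|W\|\lesssim K\dz(t)\le e^{-3K/(10\sqrt2)}\le e^{-K/5}.
\]
By \eqref{sob} this bounds the spatial derivatives in $i)$. The time derivatives are then bounded using \eqref{pert}.
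\end{proof}

\section{Growth of Sobolev norms}\label{s4}

\subsection{Transfer to high frequency}

We now view the solution of Section \ref{s3} in the frame \eqref{boost}. Let
\[
t_\ell:=\frac{9}{20}N\ell+\frac{11}{20}\frac{\ell}{N},\qquad
I_\ell:=\Big[t_\ell-\frac{N\ell}{4K},\ t_\ell+\frac{N\ell}{4K}\Big].
\]

\begin{prop}\label{block}
For large $\ell$ there are data $U_\ell\in C_c^\infty(B(0,3N\ell))$ such that, for every $k$,
\begin{equation}\label{datasize}
\|U_\ell\|_{H^k}\lesssim K^6N^{1/2}\ell^{-1/4}.
\end{equation}
Every smooth solution of \eqref{DKG} whose data equal $U_\ell$ on $B(0,3N\ell)$ satisfies, for all $s\ge0$,
\begin{equation}\label{growth}
\mathcal M_s(t)\gtrsim_s K^{-5}N^{s+1/2}\ell^{-1/4}\qquad\mbox{for }t\in I_\ell .
\end{equation}
\end{prop}

\begin{proof}
In this proof, the coordinates and fields of the statement carry primes. They are related to those of Section \ref{s3} by \eqref{boost}. On $\{|x|\le R,\ t\le T\}$ we define
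\[
\psi=e^{i(t-x)/2}\big(\Phi_*+1_{\{t\ge0\}}\Theta\big),\qquad v=v_*+1_{\{t\ge0\}}\eta .
\]
This is a smooth solution of \eqref{pq} away from the support of the Cauchy data of $W$. That support lies in $\{t=0,\ x>0\}$, where $t'=-\frac12(N-N^{-1})x<0$. So we have a smooth solution in the part of this domain where $t'\ge0$.

{\bf Step 1.} We identify the relevant domain of dependence. For $\tau\in I_\ell$ let
\[
\mathcal O_\tau=\Big\{t'=\tau,\quad \Big|t+x-\frac{11}{10}\ell\Big|\le\frac1{2a},\quad |y|\le\frac w8\Big\}.
\]
Since $2t'=N(t-x)+N^{-1}(t+x)$, we have $|t-x-\frac9{10}\ell|\le1/a$ on $\mathcal O_\tau$. Hence $\mathcal O_\tau\subset\mathcal Q$.

The functions $t$ and $t\pm x$ are nondecreasing along future directed causal curves. So in the causal past of $\mathcal O_\tau$ we have
\[
t\le T,\qquad t-x\le\ell,\qquad t+x\le6\ell/5 .
\]
If also $t'\ge0$, then $t+x\ge-N^2\ell$ and $t-x\ge-6\ell/(5N^2)$, and therefore $|x|\le N^2\ell<R$. Thus our solution is defined on the part of the causal past of $\mathcal O_\tau$ where $t'\ge0$.

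On $\{t'=0\}$ we have $t-x=-x'/N$ and $t+x=Nx'$. So the causal past of $\mathcal O_\tau$ meets this plane inside the rectangle
\[
\mathcal R=\Big\{-N\ell\le x'\le\frac{6\ell}{5N},\quad|y|\le N\ell\Big\}.
\]
Choose a smooth cut-off $\chi(x',y)$ which equals $1$ on $\mathcal R$ and is supported in
\[
\Big\{-2N\ell\le x'\le\frac{7\ell}{5N},\quad |y|\le2N\ell\Big\}.
\]
Its derivatives can be bounded uniformly in $\ell$. Set
\[
U_\ell:=\chi\cdot(\psi',v',\partial_{t'}v')|_{t'=0}.
\]
On the support of $\chi$ we have $|x|\le R$ and $t\le7\ell/10$, so $U_\ell$ is well defined. Any smooth solution as in the statement coincides with $(\psi',v')$ on $\mathcal O_\tau$.

{\bf Step 2.} We prove \eqref{datasize}. By Proposition \ref{inst}\,$i)$, the contribution of $W$ is $O(\ell^Ce^{-K/5})$, which is smaller than any negative power of $\ell$.

For the beam, note that $\partial_{t'}\pm\partial_{x'}=N^{\pm1}(\partial_t\pm\partial_x)$. The operator $N(\partial_t+\partial_x)$ annihilates $e^{i(t-x)/2}$, and it costs only a factor $N/R\le1$ when it falls on $(\Phi_*,v_*)$. The operators $N^{-1}(\partial_t-\partial_x)$ and $\partial_y$ cost bounded factors. By \eqref{beamest} and \eqref{sob}, the $L^2_y$ norms of the beam parts of $p'$, $q'$, $v'$, and of each of their derivatives, are at most a constant times
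\[
N^{-1/2}aw^{1/2},\qquad N^{1/2}(a/N)w^{1/2},\qquad a^2w^{1/2},
\]
respectively. Each of these is at most $N^{-1/2}aw^{1/2}$. Integrating in $x'$ over an interval of length $O(N\ell)$, we get
\[
\|U_\ell\|_{H^k}\lesssim a(\ell w)^{1/2}=K^6N^{1/2}\ell^{-1/4}.
\]

{\bf Step 3.} We prove \eqref{growth}. On $\mathcal O_\tau$ we have $\dz(t)\sim\dz_*:=aK^{-10}$. Also $|Q_*|+|v_*|\lesssim a/N\lesssim K^{-10}\dz_*$. By \eqref{asym}, on $\mathcal O_\tau$,
\begin{equation}\label{onO}
q'=N^{1/2}\dz(t)\big(e^{-i(t+x)/2}+O(K^{-7})\big),\qquad v'=-\sqrt2\,\dz(t)\big(\cos t+O(K^{-7})\big).
\end{equation}
On the plane $\{t'=\tau\}$ define
\[
\chi_0=\phi\Big(2a\Big(t+x-\frac{11}{10}\ell\Big)\Big)\phi\Big(\frac{8y}w\Big),\qquad
\chi_1=\chi_0e^{-i(t+x)/2},\qquad\chi_2=\chi_0\cos t .
\]
These functions are supported in $\mathcal O_\tau$, whose area in $(x',y)$ is comparable to $A:=w/(Na)$. On this plane, $\partial_{x'}(t+x)=N$ and $\partial_{x'}t=\frac12(N-N^{-1})$. So $\chi_1$ and $\chi_2$ oscillate in $x'$ with frequency comparable to $N$, while the envelope $\chi_0$ has bandwidth $Na$. As $a\le1/N$, the parts of $\chi_1,\chi_2$ with frequency below $N/4$ have relative size $O(N^{-r})$ in $L^2$ for every $r$. Hence
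\[
\|\chi_1\|_{H^{-r}}+\|\chi_2\|_{H^{-r}}\lesssim_rN^{-r}A^{1/2}\qquad(r\ge0).
\]
On the other hand, \eqref{onO} gives
\[
\Big|\int q'\,\overline{\chi_1}\d x'\d y\Big|\gtrsim N^{1/2}\dz_*A,\qquad
\Big|\int v'\chi_2\d x'\d y\Big|\gtrsim\dz_*A .
\]
In the second estimate we used that $t$ ranges over an interval of length comparable to $1/a\gg1$. By duality, both $\|\psi'(\tau)\|_{H^s}$ and $\|v'(\tau)\|_{H^{s+1/2}}$ are at least a constant times
\[
N^{s+1/2}\dz_*A^{1/2}=N^sK^{-10}(aw)^{1/2}=K^{-9/2}N^{s+1/2}\ell^{-1/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

$i)$ Let $\nu_\sigma=(1-4\sigma)/(2+4\sigma)\in(0,1/2]$. Then
\[
\frac{\nu_\sigma}{1+\nu_\sigma}=\frac{1-4\sigma}3,\qquad \frac{1/4-\nu_\sigma/2}{1+\nu_\sigma}=\sigma .
\]
We first choose $\nu<\nu_\sigma$ close to $\nu_\sigma$, and then $\ez$ small, so that
\begin{equation}\label{choice}
\frac{\nu}{1+\nu}\ge\kappa,\qquad
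\frac14-\frac\nu2\ge\sigma(1+\nu)+10\ez,\qquad
\frac14-\frac\nu2+5\ez<\sigma'(1+\nu).
\end{equation}
Let $\ell_j=j^{1/(2\ez)}$, and write $N_j,K_j$ for the parameters \eqref{par}. Then $K_j=j^{1/2}$. The length of $I_{\ell_j}$ is comparable to $j^{-1/2}t_{\ell_j}$, while $t_{\ell_{j+1}}-t_{\ell_j}\lesssim j^{-1}t_{\ell_j}$. So for large $j$ consecutive intervals overlap, and their union contains all large times.

Put $\bx_j=(0,10jN_j\ell_j)$. The balls $B_j=B(\bx_j,3N_j\ell_j)$ are disjoint and tend to infinity. On $B_j$ we have $\langle\bx\rangle^\sigma\lesssim K_j(N_j\ell_j)^\sigma$. By \eqref{datasize} and \eqref{choice}, for each $k$ and all large $j$,
\[
\|\langle\bx\rangle^\sigma\nabla^kU_{\ell_j}(\cdot-\bx_j)\|_{L^2}\lesssim K_j^7\,\ell_j^{\sigma(1+\nu)+\nu/2-1/4}\le K_j^{-3}=j^{-3/2}.
\]
Given any data $U^\circ\in C_c^\infty$, define
\[
U^{(n)}:=U^\circ+\sum_{j\ge n}U_{\ell_j}(\cdot-\bx_j).
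\]
For large $n$ the series converges in $\mathcal X^\sigma$, and $U^{(n)}\to U^\circ$ in $\mathcal X^\sigma$ as $n\to\infty$.

Take $n$ so large that the support of $U^\circ$ meets no $B_j$ with $j\ge n$. Then Proposition \ref{block} and translation invariance apply to the solution with data $U^{(n)}$, for every $j\ge n$. For $t\in I_{\ell_j}$ we have $t\sim\ell_j^{1+\nu}$ and
\[
\mathcal M_s(t)\gtrsim_s\ell_j^{\,\nu s+\nu/2-1/4-5\ez}.
\]
By \eqref{choice}, this gives \eqref{lower} for all large $t$. Since $C_c^\infty$ is dense in $\mathcal X^\sigma$, part $i)$ follows.

$ii)$ Let $s>0$ and $\beta<(1-4\sigma)s/3-\sigma$ be rational, and let $n\in\mathbb N$. Consider the set of data for which $\mathcal M_s(t)>nt^\beta$ at some time $t>n$. It is open by continuous dependence, and dense by $i)$. By Baire's theorem, the intersection of these countably many sets is a dense $G_\delta$. On it the conclusion holds for rational $s$ and $\beta$. The general case follows because $\mathcal M_s$ is nondecreasing in $s$. \hfill$\square$

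\section{Polynomial upper bounds}\label{s5}

In this section we prove Theorem \ref{thm2}. Constants may now depend on $s$, $M$ and $\|U(0)\|_s$. Since $s\ge2$, the solution exists as long as $\|U\|_s$ stays bounded, so it suffices to prove a priori estimates. Fix $T\ge1$ and put
\[
Y=2+\sup_{[0,T]}\|U(t)\|_s,\qquad B=\log(T+Y).
\]
Let $z=v+i\langle D\rangle^{-1}\partial_tv$ and $S=\psi^*\gz^0\psi$. Then
\begin{equation}\label{zeq}
v=\Re z,\qquad(\partial_t+i\langle D\rangle)z=i\langle D\rangle^{-1}S,\qquad\|U\|_r^2=\|\psi\|_{H^r}^2+\|z\|_{H^{r+1/2}}^2 .
\end{equation}

{\bf Step 1.} We show that
\begin{equation}\label{log}
\|v\|_{L^\infty([0,T]\times\R^2)}\lesssim B .
\end{equation}
Let ${\bf j}=\psi^*\alpha\psi$. Then $\partial_t|\psi|^2+\nabla\cdot{\bf j}=0$, and $|\psi|^4=|{\bf j}|^2+S^2$. Fix $(t_0,\bx_0)$ with $t_0\le T$. For $0<\rho<t_0$, consider the backward hyperboloid
\[
\mathcal H_\rho=\big\{(t,\bx):\ 0\le t=t_0-(\rho^2+|\bx-\bx_0|^2)^{1/2}\big\}.
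\]
On $\mathcal H_\rho$ put ${\bf e}=(\bx-\bx_0)/(t_0-t)$, so that $(1-|{\bf e}|^2)^{1/2}=\rho/(t_0-t)$. By the Cauchy-Schwarz inequality,
\[
|{\bf e}\cdot{\bf j}|+(1-|{\bf e}|^2)^{1/2}|S|\le|\psi|^2 .
\]
Integrating the conservation law between $\{t=0\}$ and $\mathcal H_\rho$, we obtain
\begin{equation}\label{flux}
\int_{\mathcal H_\rho}\frac{\rho}{t_0-t}|S|\d\bx\le\int_{\mathcal H_\rho}\big(|\psi|^2+{\bf e}\cdot{\bf j}\big)\d\bx\le\|\psi_0\|_{L^2}^2 .
\end{equation}

The retarded fundamental solution of $-\Box+1$ equals $(2\pi\rho)^{-1}\cos\rho$ on $\mathcal H_\rho$. Also ${\rm d}t\,{\rm d}\bx=\rho(t_0-t)^{-1}{\rm d}\rho\,{\rm d}\bx$. The free part of $v$ is bounded by the Sobolev inequality. Therefore
\[
|v(t_0,\bx_0)|\lesssim1+\int_0^{t_0}\Big(\int_{\mathcal H_\rho}\frac{|S|}{t_0-t}\d\bx\Big)\d\rho .
\]
By \eqref{flux}, the inner integral is $O(1/\rho)$. Since $|S|\lesssim Y^2$ and $t_0-t\ge|\bx-\bx_0|$, it is also $O(TY^2)$. Splitting the outer integral at $\rho=(TY^2)^{-1}$ gives \eqref{log}.

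{\bf Step 2.} We bound the norm in the charge class. Let $I=[t_0,t_1]\subset[0,T]$ with $|I|\le1$. By \eqref{lin}, \eqref{log} and the conservation of charge,
\[
\|1_I\psi\|_{X_D^{0,b}}\lesssim\|\psi_0\|_{L^2}+\|1_I(v-M)\psi\|_{L^2}\lesssim B .
\]
Apply Duhamel's formula to \eqref{zeq}, and use duality and \eqref{bil2} with $s=0$. This gives
\[
\|z(t_1)\|_{H^{1/2}}\le\|z(t_0)\|_{H^{1/2}}+C\|1_IS\|_{X_+^{-1/2,-b}}\le\|z(t_0)\|_{H^{1/2}}+CB^2 .
\]
Summing over unit intervals, we obtain
\begin{equation}\label{base}
A:=1+\sup_{[0,T]}\|U(t)\|_0\lesssim TB^2 .
\end{equation}

{\bf Step 3.} We turn to the higher norms. For $I=[t_0,t_1]\subset[0,T]$ with $|I|\le1$, let
\[
\mathcal Z_r=\|1_I\psi\|_{X_D^{r,b}}+\|1_Iz\|_{X_+^{r+1/2,b}} .
\]
We apply \eqref{lin} and Lemma \ref{bil}, treating the Dirac mass as a source term. For $r\in\{0,s-\theta,s\}$ this gives
\[
\mathcal Z_r\lesssim\|U(t_0)\|_r+|I|^{1/16}(1+\mathcal Z_0)\mathcal Z_r .
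\]
Suppose that $|I|\le cA^{-16}$ with $c$ small. A continuity argument in $t_1$ gives $\mathcal Z_0\lesssim\|U(t_0)\|_0$. It follows that $\mathcal Z_r\lesssim\|U(t_0)\|_r$ for all three values of $r$.

The linear terms of the system, including the mass terms, preserve $\|\cdot\|_s$. So the energy identity reads
\[
\|U(t_1)\|_s^2-\|U(t_0)\|_s^2=2\Re\int_I\Big(\big\langle-iv\gz^0\psi,\psi\big\rangle_{H^s}+\big\langle i\langle D\rangle^{-1}S,z\big\rangle_{H^{s+1/2}}\Big)\d t .
\]
By duality and Lemma \ref{bil}, the right hand side is $O(\mathcal Z_0\mathcal Z_{s-\theta}\mathcal Z_s)$. Put $G(t)=1+\|U(t)\|_s^2$. Interpolating $\|U\|_{s-\theta}$ between $\|U\|_0$ and $\|U\|_s$, we get
\[
G(t_1)\le G(t_0)+CA^2G(t_0)^{1-\theta/(2s)} .
\]
By concavity, this implies
\[
G(t_1)^{\theta/(2s)}\le G(t_0)^{\theta/(2s)}+CA^2 .
\]
We cover $[0,T]$ by $O(TA^{16})$ such intervals and use \eqref{base}. Since $\theta=1/20$,
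\[
Y^{1/(20s)}\lesssim TA^{18}\lesssim T^{19}\log^{36}(T+Y).
\]
Hence $Y\lesssim T^{400s}$, and so $B\lesssim\log(2+T)$. The other two estimates in Theorem \ref{thm2} now follow from \eqref{log} and \eqref{base}. \hfill$\square$

\end{document}
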